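\documentclass[10pt,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
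\newcommand{\CW}{\lambda_{\rm CW}}

\title{Finite type invariants and the coexact spectrum of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the Casson--Walker invariant of a hyperbolic rational homology sphere, and each primitive part of its Kontsevich--Kuperberg--Thurston invariant, by the volume plus a sum of negative powers of the small eigenvalues on coexact $1$-forms. The constants depend only on the degree and on a lower bound for the injectivity radius, and the power is optimal. Under a uniform spectral gap these invariants grow at most linearly, and their ratio to the volume is continuous for Benjamini--Schramm convergence. The proof estimates configuration space integrals over trivalent graphs by operator norms.
\end{abstract}

\tableofcontents

\section{Introduction}

By Mostow rigidity, the topology of a hyperbolic rational homology $3$-sphere $M$ determines each of the following:
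\begin{enumerate}[(A)]
\item its geometry, in particular its volume and injectivity radius;
\item the eigenvalues $0<\lambda_1^*\le\lambda_2^*\le\cdots$ of its Laplacian on coexact $1$-forms;
\item its gauge theoretic invariants, such as Floer homology, the Casson--Walker invariant $\CW$, and the perturbative generalizations of $\CW$.
\end{enumerate}
How these data constrain one another is only partly understood.

Between (A) and (B) one has the trace formula~\cite{LL1} and isoperimetric estimates~\cite{LS,Rudd}. With the injectivity radius bounded below and the volume tending to infinity, $\lambda_1^*$ can decay exponentially~\cite{Rudd}, and it can stay away from zero~\cite{AAGLZ,LL3}.

The link to (C) was opened by Lin and Lipnowski, who showed that $\lambda_1^*>2$ forces reduced monopole Floer homology to vanish~\cite{LL1}. They ask in~\cite[Questions 1 and 2]{LL2} for bounds on, and formulas for, the Fr{\o}yshov invariants in terms of hyperbolic geometry. Bounds were obtained for minimal $L$-spaces in~\cite{LL2}, and in terms of volume, injectivity radius and $\lambda_1^*$ by Lin~\cite{Lin}. These arguments control the gradings of solutions to the Seiberg--Witten equations, but not their number. We are not aware of a corresponding estimate for the Casson invariant, which is a count.

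In this paper we solve the corresponding problem for $\CW$ and for all higher finite type invariants. Let $Z(M)=\exp\sum_{n\ge1}z_n(M)$ be the Kontsevich--Kuperberg--Thurston invariant~\cite{Kon,KT,Les1}. Its primitive part $z_n(M)$ lies in a finite dimensional space $\cA_n$ spanned by connected trivalent graphs with $2n$ vertices, on which we fix a norm. The first term is $z_1=\frac12\CW\,[\theta]$. Our main estimate is

\begin{thm}\label{thm:bound}
For each $n\ge1$ and $\eps>0$ there is a constant $C$ such that every hyperbolic rational homology sphere $M$ with $\inj(M)\ge\eps$ satisfies
$$
 |z_n(M)|\le C\Bigl(\vol(M)+\sum_{\lambda_j^*\le1}(\lambda_j^*)^{-3n/2}\Bigr).
$$
In particular, $|\CW(M)|\le C\bigl(\vol(M)+\sum_{\lambda_j^*\le1}(\lambda_j^*)^{-3/2}\bigr)$.
\end{thm}

At most $C\vol(M)$ eigenvalues occur in the sum. So if the Casson--Walker invariant exceeds a suitable multiple of the volume, then $\lambda_1^*\le C(\vol(M)/|\CW(M)|)^{2/3}$. The next result shows that the spectral term cannot be improved to a smaller power.

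\begin{thm}\label{thm:sharp}
Let $n\ge1$ and $q=(3+\sqrt5)/2$. There are $c>0$ and hyperbolic integer homology spheres $M_k$, for all large $k$, such that
$$
 \inj(M_k)\ge c,\qquad \vol(M_k)\le k/c,\qquad
 \lambda_1^*(M_k)\ge c\,k^{-1}q^{-2k},\qquad |z_n(M_k)|\ge c\,q^{3nk}.
$$
Hence Theorem~\ref{thm:bound} becomes false if $3n/2$ is replaced by any smaller number.
\end{thm}

When there is a spectral gap, $z_n$ behaves like the integral of a local density.

\begin{thm}\label{thm:gap}
Let $n\ge1$ and $\delta>0$.

(a) There is a constant $C$ such that $|z_n(M)|\le C\vol(M)$ for all hyperbolic rational homology spheres with $\lambda_1^*\ge\delta$.

(b) If a sequence $M_i$ of such manifolds with $\vol(M_i)\to\infty$ converges in the sense of Benjamini--Schramm, then $z_n(M_i)/\vol(M_i)$ converges. The limit depends only on the Benjamini--Schramm limit.
\end{thm}

\begin{remark}
Every real finite type invariant of integer homology spheres is a polynomial in linear functionals of the $z_n$~\cite{KT}, so Theorem~\ref{thm:bound} bounds all of them. Sequences as in Theorem~\ref{thm:gap}(b) are obtained by passing to subsequences in the families of~\cite{AAGLZ,LL3}. No assumption is made on the spectrum of the Laplacian on functions.
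\end{remark}

{\bf Relation to Floer homology. }
Up to a sign convention, $\CW(M)$ is the average over all spin$^c$ structures of $\chi(HF_{\rm red})-d/2$, where $d$ is the correction term~\cite{Rus}. Theorem~\ref{thm:bound} therefore bounds this average. For an $L$-space, minimal or not, it bounds the mean of the Fr{\o}yshov invariants. It does not bound an individual Fr{\o}yshov invariant or the rank of Floer homology.

{\bf Relation to Chern--Simons theory. }
The invariant $z_n(M)$ is a sum of integrals over configuration spaces, one for each trivalent graph, with a propagator on each edge. Three difficulties arise in estimating these integrals.

{\em Choice of propagator. }
The propagators in the definition of $z_n$ depend on a framing and a point at infinity, and have no relation to the metric. We replace them by the kernel $P$ of $d^*\Delta^{-1}$, as in Axelrod and Singer~\cite{AS}. Stokes' theorem and the vanishing of hidden faces show that this costs only a multiple of the eta invariant and a constant (Proposition~\ref{prop:formula}). Formulas of this shape go back to~\cite{AS,BC}.

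{\em Small eigenvalues on functions. }
One component of $P$ involves the inverse of the Laplacian on functions, over which we have no control. We show that it enters only through its derivative, which is an orthogonal projection (\S\ref{ss:blocks}). The underlying identity is known in physics as the factorization of the ghost momentum in Landau gauge~\cite{Tay}.

{\em Exponential volume growth. }
Even with a gap, the kernels may decay more slowly than balls grow, so pointwise bounds do not suffice. We turn each integral into a sum of products of matrix entries. Graphs with a bridge do not contribute, and for all other graphs an inequality of Mingo and Speicher~\cite{MS} bounds such sums by operator norms.

\section{The Kontsevich--Kuperberg--Thurston invariant}\label{sec:KKT}

In this section we recall the definition of $z_n$ from~\cite{Les1} and state a variation formula. Throughout, $M$ is a closed oriented rational homology $3$-sphere.

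\subsection{Graphs and configuration spaces}

A {\em graph of degree $n$} is a connected trivalent graph $\Gamma$ with a set $V$ of $2n$ vertices. Multiple edges are allowed, loops are not. It has $3n$ edges. The real vector space $\cA_n$ is spanned by such graphs with a cyclic order at each vertex, modulo the AS and IHX relations. A standard consequence of these relations is that $[\Gamma]=0$ if $\Gamma$ has a {\em bridge}, i.e.\ an edge whose removal disconnects it.

Let $\wt M^2$ be the oriented real blow-up of the diagonal in $M^2$. Its boundary is the unit tangent bundle $SM$. Fix $p\in M$, and let $C_1(M)$ be the blow-up of $M$ at $p$. The manifold with corners $C_2(M)$ is obtained from $M^2$ by blowing up $(p,p)$, and then $p\times M$, $M\times p$ and the diagonal. It has four faces:
\begin{itemize}
\item the face $\p_\infty$ over $(p,p)$;
\item the faces $\p_1=S_pM\times C_1(M)$ and $\p_2=C_1(M)\times S_pM$;
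\item the face $\p_\Delta$, which is the pullback of $SM$ to $C_1(M)$.
\end{itemize}
The last three are disjoint. The space $C_2(M)$ maps smoothly to $\wt M^2$ and has the real homology of $S^2$, generated by a fibre of $\p_\Delta$. By duality, $H^2(\p C_2(M))\cong\R$ is detected on the same fibre. A form on the boundary of a manifold with corners means a smooth form on each face, these forms agreeing on intersections.

Let $\iota$ denote the involution exchanging the two points. A form $\om$ is {\em antisymmetric} if $\iota^*\om=-\om$. The space of injective maps $V\to M\setminus p$ has a compactification $C_V(M)$, a manifold with corners, on which each oriented edge $e$ defines a smooth map $p_e:C_V(M)\to C_2(M)$. For an antisymmetric $2$-form $\om$ on $C_2(M)$ we set
$$
 I_\Gamma(\om):=\int_{C_V(M)}\bigwedge_ep_e^*\om,\qquad
 I_n(\om):=\sum_{\Gamma\text{ of degree }n}\frac{I_\Gamma(\om)}{|\Aut\Gamma|}[\Gamma]\in\cA_n,
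$$
with the orientation conventions of~\cite{Les1}. By compactness, such integrals converge absolutely for any choice of smooth forms on the edges.

\subsection{Definition and variation of the invariant}

Identify a neighbourhood of $p$ with a neighbourhood of $\infty$ in $\R^3\cup\infty$. Let $\tau$ be a trivialization of $T(M\setminus p)$ which is standard near $p$. It defines a map $\p C_2(M)\to S^2$. This map is given by $\tau$ on $\p_\Delta$, by plus or minus the projection to the sphere on $\p_1$ and $\p_2$, and by the Gauss map of $\R^3$ on $\p_\infty$. The pullback of the round area form of total area $1$ extends to a closed antisymmetric form $\om_\tau$ on $C_2(M)$.

\begin{thm}[\cite{KT,Les1}]\label{thm:KKT}
There are elements $\xi_n\in\cA_n$ such that
$$
 z_n(M):=I_n(\om_\tau)+\tfrac14p_1(\tau)\,\xi_n
$$
is a topological invariant. Here $p_1(\tau)$ is the relative Pontryagin number of a cobordism of signature zero from the standard framed ball to the complement in $M$ of a small ball around $p$.
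\end{thm}

We will need forms with other boundary values. The following statement is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:variation}
Let $\wh\om$ be a closed antisymmetric $2$-form on $[0,1]\times C_2(M)$, with restrictions $\om_0,\om_1$ to the two ends. Assume that it has integral $1$ over the fibres of $\p_\Delta$, and that on $[0,1]\times\p_1$ and $[0,1]\times\p_2$ it is pulled back from $S_pM$. Then
$$
 I_n(\om_1)-I_n(\om_0)=\int_{[0,1]\times(M\setminus p)}\varrho_n(\wh\om)+r_n.
$$
Here $r_n$ depends only on the restriction of $\wh\om$ to $[0,1]\times\p_\infty$. The $4$-form $\varrho_n(\wh\om)$ is, up to a fixed sign, the integral of $\sum_\Gamma|\Aut\Gamma|^{-1}\bigwedge_ep_e^*\wh\om\,[\Gamma]$ over the $(6n-4)$-dimensional spaces of injective maps $V\to T_xM$ modulo translation and scaling.
\end{prop}

\section{Propagators}\label{sec:prop}

In this section we split the Hodge propagator into a singular part of short range and a smooth part. From now until the end of \S\ref{sec:proofs} we fix $n$ and $\eps$, and $M$ is hyperbolic with $\inj(M)\ge\eps$. An object is called {\em universal} if it depends only on $n$ and $\eps$, and $C$ denotes universal constants. Note that $\vol(M)\ge1/C$. We set
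$$
 \rho:=\eps/(6n).
$$

\subsection{The short part}

Let $E$ be an oriented Euclidean bundle of rank $3$ with a metric connection $\nabla$. The {\em angular form} $\Om(\nabla)$ on the sphere bundle of $E$ is half the Euler form of the vertical tangent bundle with its induced connection. It is closed and restricts on each fibre to the round form of area $1$. It changes sign under the antipodal map and under reversal of the orientation of $E$.

The map $(u,r)\mapsto(\exp(-ru/2),\exp(ru/2))$ identifies $S\HH^3\times[0,\infty)$ with the blow-up of the diagonal in $\HH^3\times\HH^3$. Let $\Om$ be the pullback to this blow-up of the angular form of the Levi-Civita connection. It is closed and antisymmetric. An isometry of $\HH^3$ preserves $\Om$ if it preserves orientation, and changes its sign otherwise.

Fix a smooth function $\chi(r)$ which equals $1$ near $0$ and is supported in $[0,\rho)$. Then
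$$
 P_0:=\chi(r)\Om\quad\text{and}\quad U:=-d\chi\wedge\Om
$$
descend to a smooth form on $\wt M^2$ and a smooth form on $M^2$, respectively. On $M^2$ the form $P_0$ is $O(r^{-2})$, hence integrable. By Stokes' theorem,
\begin{equation}\label{eq:dP0}
 dP_0=\delta_\Delta-U
\end{equation}
as currents, where $\delta_\Delta$ is dual to the diagonal and has integral $1$ over $x\times M$. We write $\alpha^{i,j}$ for the component of degree $i$ in $x$ and $j$ in $y$ of a form $\alpha$ on $M^2$.

\begin{lemma}\label{lem:coclosed}
For each $x$, the components of $P_0(x,\cdot)$ are coclosed as currents on $M$.
\end{lemma}

\begin{proof}
Rotations about the geodesic through $x$ and $y$ preserve $P_0$, and reflections in planes containing it change the sign of $P_0$. Therefore $*_yP_0^{0,2}=f(r)\,dr$ with $f=O(r^{-2})$. This is the differential of an integrable function.

For the same reason, $P_0^{1,1}$ is a multiple of the area form on the normal plane of the geodesic. So its value on $w\in T_xM$ is dual to $g(r)X_w$, where $X_w$ is the Killing field of rotation about the axis $w$. This field is integrable. It is divergence free as a distribution because the flow of $X_w$ preserves $r$ and the volume.
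\end{proof}

\subsection{The long part}

Let $u_j$ be an orthonormal basis of the coexact $1$-forms with $\curl u_j=t_ju_j$ and $t_j^2=\lambda_j^*$, where $\curl=*d$. Let $f_i$ be an orthonormal basis of eigenfunctions with eigenvalues $\lambda_i$. The {\em Hodge propagator} is the Schwartz kernel of $d^*\Delta^{-1}$. It is the antisymmetric current $P$ on $M^2$ with
$$
 P^{1,1}=\pm\sum_j\frac{u_j(x)\wedge u_j(y)}{t_j},\qquad
 P^{2,0}=\pm\sum_{\lambda_i>0}\frac{(*df_i)(x)\,f_i(y)}{\lambda_i},
$$
the signs being such that $dP=\delta_\Delta+v(x)-v(y)$. Here $v$ is the volume form divided by $\vol(M)$. Note that $P$ is coclosed in each variable.

On the space of $L^2$ $1$-forms, let $\Pi$ be the orthogonal projection onto the exact forms. Let $R$ be the operator with $Ru_j=u_j/t_j$ and $R\Pi=0$. Both commute with $\Delta$, and $R\curl=1-\Pi$. We identify a current of type $(1,1)$ with the operator on $1$-forms of which it is the kernel, and set
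$$
 S:=P_0^{1,1},\qquad \UU:=*_xU^{2,1}.
$$
By Lemma~\ref{lem:coclosed} and antisymmetry, $S=(1-\Pi)S(1-\Pi)$. The kernels of $S$ and $(1+\Delta)^2\UU(1+\Delta)^2$ are universal, integrable and supported in $r<\rho$. So Schur's test gives
\begin{equation}\label{eq:schur}
 \|S\|\le C,\qquad \|(1+\Delta)^2\UU(1+\Delta)^2\|\le C.
\end{equation}

\begin{lemma}\label{lem:long}
The current $L:=P-P_0$ is a smooth antisymmetric form on $M^2$ which is coclosed in each variable. Its components $A:=L^{1,1}$ and $K:=L^{2,0}$ satisfy
$$
 A=\pm R\,\UU,\qquad D:=*_xd_yK=\pm\Pi\,\UU.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:coclosed}, $L$ is coclosed in each variable, so $d^*L=0$. By~\eqref{eq:dP0}, $dL=U+v(x)-v(y)$ is smooth. Hence $L$ is smooth by elliptic regularity.

Applying $*_x$ to the $(2,1)$-component of the last equation gives $\curl\circ A\pm D=\pm\UU$. Since $H^1(M;\R)=0$ and $L$ is coclosed in $x$, the image of $A$ is coexact and that of $D$ is exact. Now apply $R$ and $\Pi$.
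\end{proof}

In particular, $P$ is a smooth form on $\wt M^2$, so $I_n(P)$ is defined.

\subsection{Bivalent vertices}

The next lemma expresses the identity $(d^*\Delta^{-1})^2=0$ in the form in which we use it.

\begin{lemma}\label{lem:bivalent}
Consider an absolutely convergent integral of a product of forms over a power of $M$. Suppose that one variable $y$ occurs in at most two factors. Suppose that each of these is $P_0(y,z)$ or $L(y,z)$ for another variable $z$, or $P(y,p)$, or a smooth coclosed form in $y$ of degree at most $2$. Then the integral vanishes.
\end{lemma}

\begin{proof}
We integrate over $y$ first, with the other variables fixed at distinct points of $M\setminus p$. Only products of a $1$-form $\alpha$ and a $2$-form $\beta$ in $y$ contribute. Both are integrable, coclosed as currents, and smooth outside at most one point.

Suppose they are not singular at the same point. Write $*\beta=df$ and $f=f'+f''$, where $f'$ is smooth and $f''$ is supported in a region where $\alpha$ is smooth. Then $\int\alpha\wedge\beta=\pm\la\alpha,df'\ra\pm\la\alpha,df''\ra=0$.

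Since $P(y,p)$ has degree $2$ in $y$, the only remaining case is that both factors are $P_0(y,z)$ with the same $z$. Then the integral over $y$ is a $1$-form in $z$ which comes from a form on $\HH^3$ invariant under all orientation preserving isometries. Such a $1$-form is zero.
\end{proof}

\section{The invariant in terms of the Hodge propagator}

In this section we compare $z_n(M)$ with $I_n(P)$. Let $\eta(M)$ be the eta invariant of the signature operator, which is the spectral asymmetry of the sequence $(t_j)$~\cite[Proposition 4.20]{APS}.

\subsection{The comparison}

\begin{prop}\label{prop:formula}
There are universal elements $a_n,b_n\in\cA_n$ such that
$$
 z_n(M)=I_n(P)+\eta(M)\,a_n+b_n.
$$
\end{prop}

\begin{proof}
We proceed in four steps.

{\bf Step 1. }
The form
$$
 \om_P(x,y):=P(x,y)-P(x,p)-P(p,y)
$$
is smooth, closed and antisymmetric on $C_2(M)$. Expand $I_\Gamma(\om_P)$ accordingly, and write $P(x,y)=P_0+L$. If some edge carries $P(x,p)$ or $P(p,y)$, then its form does not depend on one of its endpoints, and the term vanishes by Lemma~\ref{lem:bivalent}. Hence
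$$
 I_n(\om_P)=I_n(P).
$$

Next we describe the boundary values. On $\p_\Delta$ the forms $L$ and $P(x,p)+P(p,y)$ vanish by antisymmetry, so $\om_P$ is the angular form of the Levi-Civita connection $\nabla^{LC}$. On $\p_2$ the first two terms of $\om_P$ cancel, leaving minus the round form on $S_pM$. The face $\p_1$ is symmetric to $\p_2$. On $\p_\infty$ the smooth form $L$ does not contribute, so in normal coordinates at $p$ the restriction of $\om_P$ is universal.

{\bf Step 2. }
Let $B'\subset B$ be the balls of radii $\eps/4$ and $\eps/2$ around $p$. As chart at infinity we use normal coordinates composed with a fixed inversion and reflection, with image in $B'$. Choose an oriented orthonormal frame $\sigma$ of $TM$ which on $B$ arises from the coordinate frame at $p$ by radial parallel transport. Since $\pi_2(GL_3^+)=0$, a universal modification of $\sigma$ inside $B'\setminus p$ gives a trivialization $\tau$ which is standard near $p$.

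Let $\nabla^\sigma$ be the flat connection defined by $\sigma$. Consider the connection $\nabla=(1-t)\nabla^\sigma+t\nabla^{LC}$ over $[0,1]\times M$, and set
$$
 {\rm cs}(\sigma):=\int_{[0,1]\times M}p_1(\nabla).
$$
Define a closed antisymmetric form on $[0,1]\times\p C_2(M)$ by $\Om(\nabla)$ on $\p_\Delta$ and by $\om_P$ on the other faces. These agree on $\p_\Delta\cap\p_\infty$, because there both are pulled back from the round form on the fibre $S_pM$. This is a homotopy from a form $\gamma$ on $\p C_2(M)$ to the restriction of $\om_P$.

In a frame in which the connection form vanishes at a given point, $\Om(\nabla)$ at that point is the round form plus a term linear in the curvature. So $\varrho_n(\Om(\nabla))$ is an invariant quadratic polynomial in the curvature. It therefore equals $p_1(\nabla)\,c_n$ for a universal $c_n\in\cA_n$, as in~\cite{BC}.

{\bf Step 3. }
Let $Y$ be the union of $\p_1$, $\p_2$ and the part of $\p_\Delta$ over $M\setminus{\rm int}\,B'$. We claim that $\gamma-\om_\tau$ vanishes on $Y$. On the third part this holds because $\tau=\sigma$ there. On $\p_1$ and $\p_2$ both forms are multiples of the round form, and the multiples agree because the two forms are cohomologous on $\p C_2(M)$.

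Outside $Y$ the form $\gamma-\om_\tau$ is universal. We may thus regard it as a closed form on $\p C_2(S^3)$ which vanishes on the corresponding set $Y$. That set is a disjoint union of three copies of $S^2\times D^3$, and $H^2(\p C_2(S^3))$ injects into its cohomology. Hence $H^2(\p C_2(S^3),Y)=0$. So $\gamma-\om_\tau=d\kappa$ for a universal $1$-form $\kappa$ vanishing on $Y$, which we can take to be antisymmetric.

Back on $M$, the form $\om_\tau+d(t\kappa)$ is a homotopy from $\om_\tau$ to $\gamma$ on $\p C_2(M)$. Over $M\setminus B'$ its form $\varrho_n$ vanishes, because there the integrand of degree $6n$ is pulled back from a space of dimension $6n-4$. Over $B'$ its form $\varrho_n$ is universal.

{\bf Step 4. }
Concatenate the two homotopies, after making them stationary near their ends. Together with $\om_\tau$ and $\om_P$ they give a closed form on the boundary of $[0,1]\times C_2(M)$. The obstruction to extending it lies in $H^3([0,1]\times C_2(M),\p)\cong H_4(C_2(M))=0$. So it extends to a closed form $\wh\om$, which we antisymmetrize. The restriction of $\wh\om$ to $[0,1]\times\p_\infty$ is universal. Proposition~\ref{prop:variation} now gives
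$$
 I_n(P)-I_n(\om_\tau)={\rm cs}(\sigma)\,c_n+\text{a universal constant}.
$$

Let $h(\sigma):=p_1(W,\sigma)-3\,{\rm sign}(W)$, where $\p W=M$, be the signature defect. Comparing $M$ with $S^3$ by a cobordism of signature zero which is a product over $B$, we see that $p_1(\tau)=\pm h(\sigma)$ up to a universal constant. The signature theorem~\cite[Theorem 4.14]{APS} gives $h(\sigma)=\pm{\rm cs}(\sigma)\pm3\eta(M)$. All these signs are fixed by conventions. With Theorem~\ref{thm:KKT} we obtain
$$
 z_n(M)=I_n(P)+{\rm cs}(\sigma)\,c_n'+\eta(M)\,a_n+b_n
$$
with universal $a_n,b_n,c_n'$. Changing $\sigma$ outside $B$ by a map to $SO(3)$ of nonzero degree changes ${\rm cs}(\sigma)$ and no other term. Therefore $c_n'=0$.
\end{proof}

\subsection{The eta invariant}\label{ss:eta}

Let $G={\rm Isom}^+(\HH^3)$, and fix a point $o\in\HH^3$ with a frame. Let $\mathcal X$ be the space of subgroups of $G$ whose nontrivial elements move every point by at least $2\eps$. It is compact in the Chabauty topology. A uniformly random oriented frame in $M$ presents $M$ as $\Lambda\backslash\HH^3$ with $\Lambda\in\mathcal X$, and so defines a probability measure $\mathbb P_M$ on $\mathcal X$. Benjamini--Schramm convergence means weak convergence of these measures~\cite{ABB}.

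We call a quantity $F(M)$ {\em local} if $F(M)=\vol(M)\int f\,d\mathbb P_M$ for a continuous function $f$ on $\mathcal X$ which is independent of $M$. Examples of continuous functions are
\begin{equation}\label{eq:poincare}
 f(\Lambda)=\sum_{\gamma\in\Lambda^m}\Phi(\gamma),\qquad \Phi\in C_c(G^m),
\end{equation}
and uniform limits of these. The first part of the following lemma is well known~\cite{CG,LL2}.

\begin{lemma}\label{lem:eta}
We have $|\eta(M)|\le C\vol(M)$ and $\#\{j\mid\lambda_j^*\le1\}\le C\vol(M)$. For each $T\ge1$ there is a local quantity $\eta_T$ with
$$
 |\eta(M)-\eta_T(M)|\le Ce^{-(T-1)\lambda_1^*}\vol(M).
$$
\end{lemma}

\begin{proof}
The heat kernel on $1$-forms of $M$ is the sum over $\Lambda$ of that of $\HH^3$. Gaussian bounds give $\sum_je^{-\lambda_j^*}\le C\vol(M)$, and hence the eigenvalue count.

The pointwise trace of $\curl e^{-s\Delta}$ is a sum $\sum_{\gamma\in\Lambda}k_s(\gamma)$. We have $k_s(1)=0$, because $\curl$ changes sign under reflections. For $s\le T$ the other terms are bounded by $C_Ts^{-2}\exp(-d(o,\gamma o)^2/C_Ts)$, with $d(o,\gamma o)\ge2\eps$. Therefore
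$$
 \eta_T:=\frac1{\sqrt\pi}\int_0^Ts^{-1/2}\Tr(\curl e^{-s\Delta})\,ds
$$
converges and is local, and $\eta$ is the same integral with $T=\infty$. The difference is at most $\sum_j{\rm erfc}(\sqrt T|t_j|)\le\sum_je^{-T\lambda_j^*}$, which gives the last assertion. The first one follows by taking $T=1$.
\end{proof}

\section{Graph integrals and operator norms}\label{sec:est}

In this section we estimate $I_\Gamma(P)$ for a graph $\Gamma$ of degree $n$ without bridges.

\subsection{Sums over graphs}

The following inequality is due to Mingo and Speicher~\cite{MS}, who state it with $|N|$ in place of the rank. We repeat their argument in the trivalent case. The edges of $\Gamma$ are oriented arbitrarily.

\begin{lemma}\label{lem:MS}
Let $N$ be a finite set. Assign a function $w_v:N\to\C$ to each vertex of $\Gamma$ and an $N\times N$ matrix $X_e$ to each edge. Then for every edge $e_0$,
$$
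 \Bigl|\sum_{b:V\to N}\prod_vw_v(b_v)\prod_{e=(v,v')}X_e(b_v,b_{v'})\Bigr|
 \le{\rm rank}(X_{e_0})\prod_e\|X_e\|\prod_v\|w_v\|_\infty.
$$
\end{lemma}

\begin{proof}
By the singular value decomposition we may assume that $X_{e_0}=f\otimes g$. A trivalent graph without bridges has no cut vertex. So its vertices can be ordered such that the endpoints of $e_0$ come first and last, and every other vertex has both an earlier and a later neighbour~\cite{LEC}. Reorient all other edges from earlier to later, transposing matrices where necessary. Regard $e_0$ as an input $f$ at the first vertex and an output $g$ at the last one.

Every vertex $v$ now has $i\ge1$ inputs and $j\ge1$ outputs. Assign to it the map $(\C^N)^{\otimes i}\to(\C^N)^{\otimes j}$ which sends $\delta_b^{\otimes i}$ to $w_v(b)\delta_b^{\otimes j}$ and all other basis vectors to zero. Its norm is $\|w_v\|_\infty$. The sum is obtained by applying these maps and the edge matrices to $f$ in the given order, each tensored with identities, and pairing the result with $g$.
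\end{proof}

\subsection{Clusters and blocks}\label{ss:blocks}

Substituting $P=P_0+A+K-\iota^*K$ on each edge writes $I_\Gamma(P)$ as a sum of $4^{3n}$ absolutely convergent integrals. Fix one of them and call it $J$. We call an edge
\begin{itemize}
\item {\em short} if it carries $P_0$;
\item {\em undirected} if it carries $A$;
\item {\em directed} if it carries $K$ or $\iota^*K$.
\end{itemize}
On a directed edge the form has degree $2$ at one end, the {\em tail}, and degree $0$ at the other end, the {\em head}. If two heads meet at a vertex, then the integrand has degree at most $2$ in that variable and $J=0$. We assume that this does not happen.

A {\em cluster} is a connected component of the subgraph formed by all vertices and the short edges. Its {\em legs} are the adjacent halves of edges which are not short. A cluster $Q$ defines the multilinear functional
$$
 T_Q(\alpha):=\int_{M^Q}\bigwedge_{e\text{ short in }Q}p_e^*P_0\wedge\bigwedge_{h\text{ leg of }Q}\alpha_h,
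$$
where the smooth form $\alpha_h$ is placed at the vertex of $h$. Up to sign, $J$ is the contraction of these functionals with the smooth kernels $A$ and $K$.

Expanding $A$ and $K$ in eigenforms, we see that $T_Q$ is only evaluated on the following inputs: a function at each head, a coclosed $2$-form at each tail, and a coclosed $1$-form at each undirected leg. To these inputs we associate the $1$-forms
$$
 \beta_h:=d\alpha_h,\qquad \beta_h:=*\alpha_h,\qquad \beta_h:=\alpha_h,
$$
respectively. Our aim is to express everything through the $\beta_h$. This replaces $K$ by $D=\pm\Pi\UU$ on each directed edge.

Fix a universal smooth function $\psi(a,y)\ge0$ of the distance $d(a,y)$, supported in $d(a,y)<\rho$, with $\int_M\psi(a,y)\,da=1$. There are two kinds of clusters.

{\bf Case 1 (some vertex carries no head). }
Choose such a vertex $v_0$ of $Q$. Let $T_{Q,a}$ be defined like $T_Q$ with the additional factor $\psi(a,y_{v_0})$, so that $T_Q=\int_MT_{Q,a}\,da$. Its integrand is supported where all vertices are within distance $2n\rho$ of $a$.

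If the input at some head is constant, then the corresponding variable occurs in only two factors, and $T_{Q,a}$ vanishes by Lemma~\ref{lem:bivalent}. This is true whatever functions are placed at the other heads. We may therefore replace, one head after the other,
$$
 \alpha_h(y)\quad\text{by}\quad\alpha_h(y)-\alpha_h(a)=\int_{[a,y]}\beta_h,
$$
where $[a,y]$ is the short geodesic. This rewrites $T_{Q,a}(\alpha)$ as a functional $\wt T_{Q,a}(\beta)$, which makes sense for arbitrary $1$-forms $\beta_h$.

In coordinates around $a$, the product of the forms $p_e^*P_0$ with any coordinate form is universal and integrable, being smooth on the compactified configuration space. Hence
\begin{equation}\label{eq:local}
 |\wt T_{Q,a}(\beta)|\le C\prod_h\sup_{B(a,2n\rho)}|\beta_h|.
\end{equation}

{\bf Case 2 (every vertex carries a head). }
We call the vertices of such a cluster {\em special}. At a special vertex, the two half-edges other than the head must contribute degrees $1$ and $2$. A short edge in $Q$ thus has positive degree at both ends, so only its component $P_0^{1,1}=S$ contributes. Consequently, either $J=0$ or each special vertex has a head, a tail, and a third half-edge which is undirected or short.

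Let $c$ be the function at the head, $\varphi$ the coclosed $2$-form at the tail, and $\zeta$ the $1$-form supplied by the third edge. The kernels $A$ and $S$ are coexact in both variables, so $\zeta=\curl R\zeta$. Since $*\varphi$ is closed,
$$
 \int_Mc\,\zeta\wedge\varphi=\la\zeta,c*\varphi\ra=\la R\zeta,\curl(c*\varphi)\ra=\int_MR\zeta\wedge dc\wedge*\varphi.
$$
So at the cost of a factor $R$ on its third half-edge, a special vertex $Q$ contributes the functional $\int_M\wt T_{Q,a}\,da$ with
$$
 \wt T_{Q,a}(\beta_1,\beta_2,\beta_3):=\int_M\psi(a,\cdot)\,\beta_1\wedge\beta_2\wedge\beta_3.
$$
This functional also satisfies~\eqref{eq:local}.

\smallskip
A {\em block} is a cluster as in Case 1 or a single special vertex. We summarize the discussion as follows.

\begin{lemma}\label{lem:blocks}
Either $J=0$, or $\pm J$ is the contraction of the functionals $\int_M\wt T_{Q,a}\,da$ of the blocks with the following operators:
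\begin{itemize}
\item $\Pi\UU$ on each directed edge;
\item $R^{i+1}\UU R^j$ on each undirected edge, where $i,j\in\{0,1\}$ record whether the two endpoints are special;
\item $RSR$ on each short edge between special vertices.
\end{itemize}
The total number of factors $R$ is at most $3n$.
\end{lemma}

\begin{proof}
Only the count remains. There is one factor for each undirected edge and one for each special vertex. Each special vertex is the head of a directed edge, and distinct special vertices give distinct directed edges.
\end{proof}

\subsection{Discretization}

Let $F=(F_1,\dots,F_m)$ be bounded operators on $1$-forms which commute with $\Delta$, one for each occurrence of $R$ or $\Pi$ in Lemma~\ref{lem:blocks}. Let $J(F)$ be the contraction obtained by substituting them. It is well defined: the edges containing $\UU$ still have smooth kernels, and an edge containing $S$ pairs the two smooth forms $*(\beta_1\wedge\beta_2)$ coming from its endpoints. Note that $J(F)$ is multilinear in $F$.

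\begin{prop}\label{prop:est}
We have $|J(F)|\le C\vol(M)\prod_i\|F_i\|$. If some $F_i$ has rank one, then $|J(F)|\le C\prod_i\|F_i\|$.
\end{prop}

\begin{proof}
Let $N\subset M$ be a maximal $\rho$-separated set, and let $M_b$, $b\in N$, be its Voronoi cells. Then $|N|\le C\vol(M)$, and the balls $B(b,\eps)$ have universally bounded overlap. For $a\in M_b$ the functional $\wt T_{Q,a}$ sees only $B(b,\eps/2)$, because $(2n+1)\rho\le\eps/2$.

Use normal coordinates to place each $B(b,\eps)$ in a fixed flat torus. Let $e_\mu$, $\mu\in\Z^3\times\{1,2,3\}$, be the Fourier basis of $1$-forms on the torus, and let $\la\mu\ra$ be $1$ plus the length of the frequency. Fix a cutoff function supported in $B(b,\eps)$ and equal to $1$ on $B(b,\eps/2)$. For a $1$-form $\beta$ on $M$, let $E_\mu\beta(b)$ be the $\mu$-th Fourier coefficient of its product with the cutoff. Interior elliptic estimates and bounded overlap show that, as operators from $L^2$ to $\ell^2(N)$,
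\begin{equation}\label{eq:E}
 \|E_\mu\|\le C,\qquad \|E_\mu(1+\Delta)^{-2}\|\le C\la\mu\ra^{-4}.
\end{equation}
On $B(b,\eps/2)$ we have $\beta=\sum_\mu E_\mu\beta(b)\,e_\mu$. Therefore
$$
 \int_M\wt T_{Q,a}(\beta)\,da=\sum_{(\mu_h)}\sum_{b\in N}w_Q^\mu(b)\prod_hE_{\mu_h}\beta_h(b),
 \qquad w_Q^\mu(b):=\int_{M_b}\wt T_{Q,a}\bigl((e_{\mu_h})_h\bigr)\,da.
$$
By~\eqref{eq:local}, $\|w_Q^\mu\|_\infty\le C$.

For a special vertex more is true. There $w_Q^\mu(b)$ is zero or, up to sign, a Fourier coefficient of the function $\int_{M_b}\psi(a,\cdot)\,da$, taken at the sum of the three frequencies. This function has universally bounded derivatives. So for fixed $\mu_1,\mu_2$,
\begin{equation}\label{eq:special}
 \sum_{\mu_3}\|w_Q^\mu\|_\infty\le C.
\end{equation}

Fix an index $\mu_h$ for every half-edge $h$ occurring in the contraction. An edge with operator $O$ and indices $\mu,\mu'$ then gives the matrix $X_e=E_\mu OE_{\mu'}^t$. If $O$ contains $\UU$, we commute $(1+\Delta)^2$ past the $F_i$ and use~\eqref{eq:schur} and~\eqref{eq:E} to get
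$$
 \|X_e\|\le C\la\mu\ra^{-4}\la\mu'\ra^{-4}\prod_{F_i\text{ on }e}\|F_i\|.
$$
If $O$ contains $S$, the same bound holds without the two decaying factors.

Put the identity matrix on each edge which is short and lies inside a block. Put the weight $w_Q^\mu$ on one vertex of each block $Q$, and the weight $1$ on all other vertices. Then the term of $J(F)$ with the fixed indices is a sum of the kind considered in Lemma~\ref{lem:MS}. Every $X_e$ has rank at most $|N|$, and if some $F_i$ has rank one, then some $X_e$ has rank at most one.

It remains to sum the resulting bounds over the indices. We first sum over the indices on edges containing $S$, using~\eqref{eq:special}. This is possible because each special vertex meets at most one such edge. All other indices are then summable, since $\sum_\mu\la\mu\ra^{-4}<\infty$.
\end{proof}

\section{Proofs of the upper bounds}\label{sec:proofs}

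In this section we prove Theorems~\ref{thm:bound} and~\ref{thm:gap}.

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
By Proposition~\ref{prop:formula} and Lemma~\ref{lem:eta}, it suffices to bound $I_n(P)$. Graphs with a bridge do not contribute, so it suffices to bound each integral $J$ from \S\ref{ss:blocks}.

Let $\lambda_1^*,\dots,\lambda_l^*$ be the eigenvalues which are at most $1$, and let $\pi_j$ be the orthogonal projection onto $u_j$. Write
$$
 R=R'+\sum_{j=1}^lt_j^{-1}\pi_j,\qquad\|R'\|\le1,
$$
and expand each of the at most $3n$ factors $R$ in Lemma~\ref{lem:blocks}. By Proposition~\ref{prop:est}, the term in which all factors are $R'$ is at most $C\vol(M)$.

Group the other terms according to the smallest index $j$ which occurs and the first factor in which it occurs. The sum over one group is $\pm J(F)$ for the following substitution. The distinguished factor is replaced by $t_j^{-1}\pi_j$, the earlier factors by $R'+\sum_{j<i\le l}t_i^{-1}\pi_i$, and the later ones by $R'+\sum_{j\le i\le l}t_i^{-1}\pi_i$. The factors $\Pi$ are kept.

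The operators substituted for $R$ commute with $\Delta$ and have norm at most $|t_j|^{-1}$, and one of them has rank one. So the group contributes at most $C|t_j|^{-3n}=C(\lambda_j^*)^{-3n/2}$. There are at most $3n$ groups for each $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For hyperbolic rational homology spheres, a lower bound on $\lambda_1^*$ implies a lower bound $\eps$ on the injectivity radius; see~\cite{LL1} and~\cite[\S2.6]{AAGLZ}. So (a) follows from Theorem~\ref{thm:bound} and the eigenvalue count in Lemma~\ref{lem:eta}.

For (b), it suffices to find for each $s>0$ a local quantity which differs from $z_n(M)-b_n$ by at most $s\vol(M)$ whenever $\lambda_1^*(M)\ge\delta$. By Proposition~\ref{prop:formula} and Lemma~\ref{lem:eta}, it is enough to do this for each integral $J$.

The spectrum of $\curl$ lies in $\{0\}\cup\{|t|\ge\sqrt\delta\}$. So $R$ and $\Pi$ are of the form $f(\curl)$ for real functions $f\in C_0(\R)$ which depend only on $\delta$. Approximate these two functions uniformly by real functions whose Fourier transforms lie in $C_c^\infty(\R)$, and let $F$ be the resulting substitution. Replacing one factor at a time and applying Proposition~\ref{prop:est}, we see that $|J\mp J(F)|\le s\vol(M)$ if the approximation is good enough.

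We claim that $J(F)$ is local. The group $e^{it\curl}$ has finite propagation speed. Hence each edge operator in $J(F)$ is the sum over $\Lambda$ of a $G$-invariant operator of finite range on $\HH^3$. The functionals $\wt T_{Q,a}$ also come from $G$-equivariant functionals on $\HH^3$.

Fix the point $a$ of one block and lift it to $o$. Choose a spanning tree in the graph whose vertices are the blocks, and unfold the integrals over the points $a$ of the other blocks along this tree. What remains is one sum over $\Lambda$ for each edge outside the tree. The summand is a continuous compactly supported function of these group elements which does not depend on $M$. So $J(F)$ is the integral over $a\in M$ of a function of the form~\eqref{eq:poincare}.
\end{proof}

\section{Optimality of the exponent}

In this section we prove Theorem~\ref{thm:sharp}. As in~\cite{Rudd,AAGLZ}, the examples arise by gluing fixed pieces along high powers of a pseudo-Anosov map. Constants may now depend on all choices, but not on $k$.

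\subsection{Three facts}

We call a compact $3$-manifold {\em simple} if it is irreducible and boundary irreducible and contains no essential tori or annuli. Gluing simple manifolds along whole boundary components of genus at least $2$ gives a simple manifold. The {\em Lagrangian} of a homology handlebody $H$ is the kernel of $H_1(\p H)\to H_1(H)$. We use the following results.

\begin{enumerate}[(i)]
\item (Myers~\cite{Myers}) Let $X$ be a compact connected orientable $3$-manifold. A nonempty proper compact $1$-manifold in $X$ which meets each boundary sphere in at least two points is homotopic rel boundary to one with simple exterior.

\item (Brock, Minsky, Namazi and Souto~\cite[Theorem 8.1]{BMNS}, in a special case) Let $X^\pm$ be simple with boundary a connected surface $\Sigma$ of genus at least $2$, and let $\phi$ be pseudo-Anosov on $\Sigma$. For large $k$, the manifold $X^+\cup_{\phi^k}X^-$ is hyperbolic and bi-Lipschitz to a model, with a constant independent of $k$. The model consists of $X^+$ and $X^-$ with fixed metrics, joined by $k$ consecutive fundamental domains in the infinite cyclic cover of the mapping torus of $\phi$.

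\item (Lescop~\cite{Les2}) Let $G_1,\dots,G_{2n}$ be disjoint homology handlebodies in a homology sphere. For $W\subset\{1,\dots,2n\}$, let $M_W$ be obtained by replacing each $G_v$ with $v\in W$ by a homology handlebody $G_v'$ with the same boundary and Lagrangian. Then $\sum_W(-1)^{|W|}z_n(M_W)$ is computed as follows. Place the triple intersection form of $G_v\cup-G_v'$ at a trivalent vertex $v$, sum over all pairings of the $6n$ half-edges which give a connected graph, and contract along the edges with the linking pairing.
\end{enumerate}

\subsection{The construction}

Let $\Gamma$ be the cycle of length $2n$ with every second edge doubled. It is a bipartite graph of degree $n$. Its class is nonzero, because the $\mathfrak{so}_3$ weight system takes the value $\pm3\cdot2^n$ on it.

Let $S^3=H^+\cup_\Sigma H^-$ be the Heegaard splitting of genus $6n$. Write $H_1(H^+)$ as a sum of copies of $\Z^2$, one for each edge of $\Gamma$, and give $H_1(H^-)$ the basis dual under linking. Choose a pseudo-Anosov map $\phi$ which preserves both Lagrangians and acts on each copy of $\Z^2$ by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. This is possible because every symplectic matrix is realized by a pseudo-Anosov map~\cite{Pap}. The action on $H_1(\Sigma)$ is diagonalizable with eigenvalues $q^{\pm1}$.

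The manifolds $H^+\cup_{\phi^k}H^-$ are integer homology spheres. Let $m_e^\pm\in H_1(H^\pm)$ be the first basis vector in the summand of the edge $e$. The linking number of $m_e^+$ and $m_{e'}^-$ is zero for $e\ne e'$. For $e=e'$ it is a Fibonacci number $\ell_k\ge q^k/C$. Linking numbers of two curves on the same side do not depend on $k$, since $\phi$ preserves the Lagrangians.

Assign the two colour classes of $\Gamma$ to $H^+$ and $H^-$. For each vertex $v$ choose a genus $3$ handlebody on its side, whose handles represent the classes $m_e^\pm$ of the three edges at $v$. We take these handlebodies to be disjoint. Applying (i) to the cores of their handles, we may assume that their exteriors in $H^+$ and $H^-$ are simple.

Next choose simple homology handlebodies $G^0,G^1$ of genus $3$ with the standard Lagrangian such that $G^0\cup-G^1$ has nonzero triple intersection form. To obtain them, start with the standard handlebody and its Borromean surgery. In each, take a null-homotopic knot with simple exterior by (i), and perform $1/m$ surgery with $m$ large. The result is simple by Thurston's Dehn filling theorem applied to the double, and the surgery changes neither the Lagrangian nor the triple intersection form.

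For $W\subset V$, replace the handlebody of $v$ by $G^1$ if $v\in W$ and by $G^0$ otherwise. This turns $H^\pm$ into simple homology handlebodies $X_W^\pm$ with the same Lagrangians, and does not change linking numbers. Set
$$
 M_{k,W}:=X_W^+\cup_{\phi^k}X_W^-.
$$

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By (ii), for large $k$ the integer homology spheres $M_{k,W}$ are hyperbolic, with injectivity radius at least $1/C$ and volume at most $Ck$.

{\bf The invariant. }
By (iii), $\sum_W(-1)^{|W|}z_n(M_{k,W})$ is a polynomial in $\ell_k$ of degree at most $3n$ whose coefficients do not depend on $k$. Only the pairing given by $\Gamma$ contributes to $\ell_k^{3n}$, so this coefficient is a nonzero multiple of $[\Gamma]$. Hence for each large $k$ there is a $W$ with $|z_n(M_{k,W})|\ge q^{3nk}/C$. Let $M_k$ be this manifold.

{\bf The eigenvalue. }
The bound on $\lambda_1^*$ is equivalent to the assertion that every exact $2$-form $\beta$ of $L^2$ norm $1$ has a primitive of norm at most $C\sqrt k\,q^k$. This can be checked in the model.

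Cover the model by slight thickenings $O_0,\dots,O_{k+1}$ of its pieces, such that only consecutive ones overlap, in collars of $\Sigma$. They have finitely many isometry types. So $\beta$ has a primitive $\alpha_j$ of norm at most $C$ on each $O_j$.

Identify the first cohomology of all overlaps with $H^1(\Sigma)$, and let $|\cdot|_j$ be the norm given by the $j$-th overlap. Then $|x|_j\le Cq^{|i-j|}|x|_i$. The classes $x_j:=[\alpha_{j+1}-\alpha_j]$, $0\le j\le k$, satisfy $|x_j|_j\le C$.

The space $H^1(\Sigma)$ is the direct sum of the images of $H^1(X_W^+)$ and $H^1(X_W^-)$. This splitting is invariant under $\phi$, so its projections are bounded uniformly in all the norms $|\cdot|_j$. Write $x_j=x_j^++x_j^-$ accordingly, and set
$$
 y_j:=\sum_{i\ge j}x_i^+-\sum_{i<j}x_i^-,\qquad 0\le j\le k+1.
$$
Then $y_{j+1}-y_j=-x_j$, the class $y_0$ extends over $X_W^+$, and $y_{k+1}$ extends over $X_W^-$. Each $y_j$ is represented by a closed form of norm at most $Cq^k$ on $O_j$. Adding these forms to the $\alpha_j$, we get primitives whose differences on the overlaps are exact. By the Poincar\'e inequality these differences are differentials of functions of norm at most $Cq^k$. Patching with cutoff functions gives a global primitive of norm at most $C\sqrt k\,q^k$.

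{\bf The exponent. }
Let $0\le a<3n/2$. By Lemma~\ref{lem:eta} at most $Ck$ eigenvalues are below $1$, so
$$
 \vol(M_k)+\sum_{\lambda_j^*\le1}(\lambda_j^*)^{-a}\le Ck\,(kq^{2k})^a=o(q^{3nk}).
$$
This proves the last assertion for such $a$, and hence for all $a<3n/2$.
\end{proof}

\appendix
\section{Boundary faces}\label{app}

In this appendix we prove Proposition~\ref{prop:variation}. The arguments are those of Kontsevich~\cite{Kon} and Lescop~\cite{Les1}. Lescop works with forms which are pulled back from $S^2$ on the boundary. That the hidden faces vanish under a symmetry assumption alone is as in Bott and Cattaneo~\cite{BC} and in Cieliebak and Volkov~\cite[Appendix A]{CV}.

We apply Stokes' theorem to the closed form $\bigwedge_ep_e^*\wh\om$ on $[0,1]\times C_V(M)$. By~\cite{Les1}, the open faces of codimension one of $C_V(M)$ are of two kinds.

{\bf Faces at infinity. }
Here the points of a nonempty subset $Q\subset V$ tend to $p$. The face is the product of the configuration space of $V\setminus Q$ in $M\setminus p$ with the space of configurations of $Q$ in $T_pM\setminus0$ modulo scaling.

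Suppose that $Q\ne V$. By assumption, the forms on all edges which meet $Q$ do not involve the first factor. The other edges have total degree less than $3|V\setminus Q|$, because $\Gamma$ is connected. So the integrand vanishes.

For $Q=V$ all edges map to $\p_\infty$, and these faces give the term $r_n$.

{\bf Collapsing faces. }
Here the points of a subset $Q$ with $|Q|\ge2$ collide at a point $x\in M\setminus p$. The face is a bundle whose fibre consists of the configurations $(w_v)_{v\in Q}$ in $T_xM$ modulo translation and scaling. The edges within $Q$ map to $\p_\Delta$ by their directions, and all other edges do not depend on the fibre.

The faces with $Q=V$ give the integral of $\varrho_n(\wh\om)$. If $Q\ne V$, then the induced subgraph $\Gamma_Q$ has a vertex of valence at most $2$, and one of the following cases occurs.

\begin{enumerate}[(1)]
\item $\Gamma_Q$ is disconnected. Translating one component changes no edge direction. On a dense subset of the fibre, such translations give nonzero tangent vectors annihilated by all edge maps, so the integrand vanishes.

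\item $\Gamma_Q$ is connected, $|Q|\ge3$, and some vertex has valence $1$. Sliding this vertex along its edge shows in the same way that the integrand vanishes.

\item Some vertex $v$ has valence $2$ in $\Gamma_Q$, with neighbours $v'$ and $v''$ which may coincide. By antisymmetry we may orient the two edges as $(v',v)$ and $(v,v'')$. The involution $w_v\mapsto w_{v'}+w_{v''}-w_v$ of the fibre is defined outside a set of measure zero. It exchanges the directions of these two edges and so preserves the integrand. Since it reverses orientation, the integral vanishes.

\item $\Gamma_Q$ consists of a single edge. Integration over the fibre gives the factor $1$. What remains is the integral associated to the graph with this edge contracted. In the sum over all graphs these terms cancel by the IHX relation, exactly as in~\cite{Les1}.
\end{enumerate}
This proves Proposition~\ref{prop:variation}.\qed

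\end{document}
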